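\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Emptiness formation in the massive XXZ chain]
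{Exact asymptotics of the emptiness formation probability in the massive XXZ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The emptiness formation probability $P(m)$ is the probability that $m$ consecutive spins point up in the ground state of the XXZ chain. For every anisotropy $\Delta>1$ we prove that $P(m)=C^{-m^2}(A_m+O(e^{-cm}))$. Here $C$ and $A_m$ are explicit infinite products, and $A_m$ depends only on the parity of $m$. This establishes the Gaussian rate predicted by Kitanine, Maillet, Slavnov, and Terras, and determines all further terms up to an exponentially small relative error.

The quantity $P(m)$ is an $m$-fold integral of an Izergin--Korepin determinant. We continue it in the spectral parameters by means of a six vertex partition function with a block of cross vertices. The Yang--Baxter equation and an analytic version of Izergin--Korepin interpolation then reduce the problem to a single special point, where the integral can be analyzed.
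\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Consider the periodic XXZ chain of even length $L$,
\[
H_L=\sum_{j=1}^L\bigl(\sigma^x_j\sigma^x_{j+1}+\sigma^y_j\sigma^y_{j+1}+\Delta\,\sigma^z_j\sigma^z_{j+1}\bigr).
\]
For $\Delta>-1$ its ground state $\Psi_L$ is unique and has zero magnetization \cite{AL}. The \emph{emptiness formation probability} is
\[
P(m)=\lim_{L\to\infty}\Bigl\langle\Psi_L,\prod_{j=1}^m\frac{1+\sigma^z_j}{2}\,\Psi_L\Bigr\rangle .
\]
Equivalently, it is the probability that $m$ consecutive vertical arrows of the six vertex model point up. It is a basic test case in the theory of correlation functions of integrable models \cite{KBI}. A multiple integral for it was found by vertex operators \cite{JM} and by the algebraic Bethe Ansatz \cite{KMT}.

Finding the behavior of $P(m)$ for large $m$ is a long-standing problem. The integrand contains an Izergin--Korepin determinant, which neither factorizes nor has an evident sign. To our knowledge, asymptotics up to a factor $1+o(1)$ have been available only at the free fermion point $\Delta=0$ \cite{STN} and at $\Delta=\frac12$, where $P(m)$ is given by a product formula \cite{KMSTa}.

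For $-1<\Delta\le1$, Korepin, Lukyanov, Nishiyama, and Shiroishi \cite{KLNS} conjectured that $P(m)\sim Am^{-\gamma}C^{-m^2}$ with explicit $C$ and $\gamma$. Kitanine, Maillet, Slavnov, and Terras obtained the leading term of $\log P(m)$ by a heuristic saddle point argument, in the critical regime \cite{KMSTb} and in the massive regime $\Delta>1$ \cite[Section 4]{KMSTd}. See \cite{AbKh} for recent hydrodynamic approaches to emptiness formation. On the rigorous side, Crawford, Ng, and Starr \cite{CNS} showed that $-\log P(m)$ lies between two constant multiples of $m^2$.

\subsection{Asymptotics in the massive regime}

We solve the problem for all $\Delta>1$. Throughout the paper,
\[
\Delta=\cosh\eta,\qquad \eta>0,\qquad q=e^{-\eta}.
\]

\begin{theorem}\label{thm:main}
There is $c=c(\eta)>0$ such that, as $m\to\infty$,
\[
P(m)=C^{-m^2}\bigl(A_m+O(e^{-cm})\bigr),
\qquad
C=q^{-1/2}\,\frac{(q^4,q^6;q^8)_\infty}{(q^2,q^8;q^8)_\infty},
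\]
where
\begin{equation}\label{eq:A}
A_m=\frac1{(-q^2;q^4)_\infty}\quad(m\text{ even}),
\qquad\quad
A_m=\frac{(-q^2;q^4)_\infty}{2\sqrt q\,(-q^4;q^4)_\infty^2}\quad(m\text{ odd}).
\end{equation}
\end{theorem}

In series form, $\log C=\frac\eta2+\sum_{n\ge1}\frac{e^{-n\eta}\sinh n\eta}{n\cosh 2n\eta}$, which is the saddle point prediction. The theorem also shows that $\log P(m)$ has no linear, logarithmic, or inverse power corrections. We have not seen \eqref{eq:A} conjectured before.

The formula is accurate already for small $m$. At $\Delta=2$ it gives $0.4952$ and $0.05081$ for $m=1,2$, while the exact values are $0.5$ and approximately $0.05091$.

\begin{remark}
We do not treat the critical regime, and we do not prove the conjecture of \cite{KLNS}. As $\eta\to0$, both amplitudes in \eqref{eq:A} are asymptotic to $e^{-\pi^2/(48\eta)}$. This is of order $\ell^{-1/24}$, where $\ell\asymp e^{\pi^2/(2\eta)}$ is the correlation length. Heuristically, it matches the conjectured value $\gamma=\frac1{12}$ at $\Delta=1$ if the crossover occurs at $m^2\asymp\ell$.
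\end{remark}

\subsection{Inhomogeneous emptiness formation probability}

The proof uses a deformation $P_m(y_1,\ldots,y_m)$ with one spectral parameter per site, such that $P_m(0,\ldots,0)=P(m)$; see \eqref{eq:PmL} and Proposition \ref{prop:integral}. Define
\begin{equation}\label{eq:f}
f(z)=q\prod_{\pm}\frac{(q^2e^{\pm2z},\,q^8e^{\pm2z};q^8)_\infty}{(q^4e^{\pm2z},\,q^6e^{\pm2z};q^8)_\infty}.
\end{equation}
This function is positive on $\ii\R$, and $f(0)=C^{-2}$. Theorem \ref{thm:main} is the case $y=0$ of the following factorization.

\begin{theorem}\label{thm:inhom}
Uniformly in $y_1,\ldots,y_m\in\ii\R$,
\[
P_m(y_1,\ldots,y_m)=\bigl(A_m+O(e^{-cm})\bigr)\prod_{j,k=1}^m f(y_j-y_k)^{1/2}.
\]
\end{theorem}

\subsection{Relation to refined Cauchy identities}

Our argument has parallels with Petrov's proof of the refined Cauchy identity for spin Hall--Littlewood functions \cite{Pet}, which builds on \cite{Ize}, \cite{WZJ}. There, the Yang--Baxter equation converts a sum of products of two Bethe wave functions into a block of cross vertices decorated by one extra column. This partition function is identified from its symmetry, a recurrence removing two variables, a degree bound, and its value at a geometric progression.

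Our partition function has a similar block of crosses with other boundary spins, decorated by the whole chain in its ground state. The result continues $P_m$ to a product of annuli. It too has a symmetry and a recurrence, and the maximum principle plays the role of the degree bound. As in \cite{Pet}, we evaluate at a geometric progression, here the $m$-th roots of unity. A further ingredient is positivity: on the boundary of the annuli, the partition function is a moment of a random analytic loop in the unit circle, and the law of this loop does not depend on $m$.

Several intermediate statements have known counterparts. Proposition \ref{prop:integral} is the formula of \cite{JM}, \cite{KMT}, \cite{KMSTb}, which we rederive in the form we need. Lemma \ref{lem:glue} is a version of the reduced quantum Knizhnik--Zamolodchikov equation \cite{BKS}, \cite{BJMST}, \cite{AK}. Lemma \ref{lem:fusion} uses fusion \cite{KRS}, and Lemma \ref{lem:loopL} uses the scattering operators of Yang and Gaudin \cite{Gau}.

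\subsection{Notation}

We write $[z]=\sinh z$, $(x;p)_\infty=\prod_{k\ge0}(1-xp^k)$, and $(x,x';p)_\infty=(x;p)_\infty(x';p)_\infty$. Set $\theta(x;p)=(x,p/x;p)_\infty$. The circle $\R/\pi\Z$ carries the measure $d\lambda/\pi$ and the Fourier basis $e^{2\ii n\lambda}$. Let
\[
p_k(\lambda)=\sum_{n\in\Z}q^{k|n|}e^{2\ii n\lambda},\qquad
r(\lambda)=\sum_{n\in\Z}\frac{e^{2\ii n\lambda}}{q^n+q^{-n}}.
\]
Then $r+p_2*r=p_1$, and $r>0$ by Poisson summation. For $d>0$ put
\[
\beta_d(z)=e^{z-d}\,\frac{\theta(e^{-2z};e^{-8d})}{\theta(e^{2z-4d};e^{-8d})}.
\]
This function is odd and satisfies $\beta_d(z+\ii\pi)=-\beta_d(z)$. It is holomorphic for $|\Re z|\le d$, where its only zeros are simple zeros on $\ii\pi\Z$. On $\Re z=\pm d$ we have $|\beta_d|=1$, since for $\Re z=d$ the two theta functions are complex conjugate. Hence $|\beta_d|<1$ inside the strip.

Positive constants $c,K$ depend only on $\eta$ and may change from line to line. Limits in $L$ are taken at fixed $m$. Inner products are antilinear in the first argument.

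\subsection{Organization of the paper}

Section \ref{sec:weights} collects facts about the six vertex model. Section \ref{sec:integral} gives the integral formula. In Section \ref{sec:Z} we introduce the decorated partition function and continue $P_m$. In Section \ref{sec:interp} we prove Theorem \ref{thm:inhom} with unspecified amplitudes, and in Section \ref{sec:roots} we compute them.

\section{Vertex weights and the ground state}\label{sec:weights}

\subsection{Vertex weights and the Yang--Baxter equation}

Let $e_\pm$ be the standard basis of $\mathbb{C}^2$, and let
\[
\sR(z)=\begin{pmatrix}a(z)&0&0&0\\0&b(z)&[\eta]&0\\0&[\eta]&b(z)&0\\0&0&0&a(z)\end{pmatrix},
\qquad a(z)=[\eta-z],\quad b(z)=[z].
\]
Subscripts indicate tensor factors. Superscripts indicate matrix entries with respect to one auxiliary factor. We have
\begin{gather}
\sR_{12}(z-w)\sR_{13}(z)\sR_{23}(w)=\sR_{23}(w)\sR_{13}(z)\sR_{12}(z-w),\label{eq:YBE}\\
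\sR(z)\sR(-z)=a(z)a(-z),\qquad \sR(z)^*=\sR(\bar z),\qquad
\sR^{\alpha\beta}(\eta-z)=\sR^{-\beta,-\alpha}(z).\label{eq:cross}
\end{gather}
In particular, $R(z)=\sR(z)/a(z)$ is unitary for $z\in\ii\R$. It fixes $e_\pm\otimes e_\pm$, and $R(0)$ is the transposition.

The monodromy matrix $\sT_0(z)=\sR_{0L}(z)\cdots\sR_{01}(z)$ satisfies
\begin{equation}\label{eq:RTT}
\sR_{00'}(z-w)\sT_0(z)\sT_{0'}(w)=\sT_{0'}(w)\sT_0(z)\sR_{00'}(z-w),
\qquad
\sT^{\alpha\beta}(z)^*=\sT^{-\alpha,-\beta}(\eta-\bar z).
\end{equation}
Its entries are $\ii\pi$-periodic up to sign.

\subsection{The ground state}

Conjugate $H_L$ by the product of $\sigma^z_j$ over odd $j$. This does not affect $P(m)$. The ground state becomes a positive unit vector $\Psi$ in the sector of zero magnetization. It is invariant under shifts and under the spin flip. It is also the Perron--Frobenius vector of the commuting transfer matrices $\tr_0\sT_0(z)$, $0<z<\eta$. Denote the eigenvalue by $\Lambda(z)$, and write $\langle O\rangle=\langle\Psi,O\Psi\rangle$.

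Put $h=a/b$ and $\varphi=[\eta]/(ab)=-(\log h)'$. Note that
\[
\varphi(\tfrac\eta2+\ii\lambda)=2p_1(\lambda),\qquad
\varphi(\ii\lambda)+\varphi(-\ii\lambda)=2p_2(\lambda).
\]
A function applied to finite sets means the product over their elements. For example, $h(z-v)=\prod_jh(z-v_j)$.

We use the following known result; see \cite{YY}, \cite{Koz}, and \cite[Theorems 3--5]{DKKMT}.

\begin{proposition}\label{prop:Bethe}
For large even $L$ there are $L/2$ distinct points $\lambda_j\in\R/\pi\Z$ with the following properties. Set $v_j=\frac\eta2+\ii\lambda_j$ and
\[
\fa(z)=\frac{b(z)^L\,h(z-v)}{a(z)^L\,h(v-z)}.
\]
Then $\fa(v_j)=-1$ for all $j$, and $\Lambda(z)=a(z)^Lh(v-z)(1+\fa(z))$. Moreover, $L^{-1}\sum_j\delta_{\lambda_j}$ converges weakly to $r(\lambda)\,d\lambda/\pi$.
\end{proposition}

Let $S=\{0<\Re z<\eta\}$.

\begin{lemma}\label{lem:Lambda}
There is $\delta>0$ such that, for large $L$, we have $|\fa(z)|\le e^{-cL}$ for $|\Re z|\le\delta$, and $\Lambda$ has no zeros in $\overline S$. Moreover, $|\Lambda(z)|/|a(z)|^L\to1$ uniformly on $\ii\R$.
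\end{lemma}

\begin{proof}
By Proposition \ref{prop:Bethe}, $|\fa|^{1/L}$ converges uniformly on $|\Re z|\le\eta/4$ to a continuous function. Use the expansion $\log|2[s+\ii x]|=s-\sum_{n\ge1}n^{-1}e^{-2ns}\cos2nx$ for $s\ge0$. It shows that the limit at $z=\ii x$ is
\[
\exp\Bigl(-\frac\eta2-\sum_{n\ge1}\frac{\tanh n\eta}{n}\cos2nx\Bigr)=|\beta_{\eta/2}(\ii x)|<1.
\]
This proves the bound on $\fa$. The last claim follows since $|h(v_j-z)|=1$ on $\ii\R$.

The function $\fa$ is periodic and holomorphic for $0\le\Re z\le\eta/2$, and $|\fa|=1$ on $\Re z=\eta/2$. Thus $|\fa|<1$ for $0\le\Re z<\eta/2$. On the middle line,
\begin{equation}\label{eq:aprime}
(\log\fa)'(\tfrac\eta2+\ii\lambda)=2Lp_1(\lambda)-2\sum_jp_2(\lambda-\lambda_j)=2Lr(\lambda)+o(L).
\end{equation}
So $\arg\fa$ increases strictly, by $\pi L$ per period. The zeros of $1+\fa$ on this line are therefore exactly the $v_j$. They are simple and cancel the poles of $h(v-z)$. The other half of $\overline S$ is covered by $\Lambda(\eta-\bar z)=\overline{\Lambda(z)}$.
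\end{proof}

From now on we use the normalization
\[
T(z)=\sT(z)/\Lambda(z),\qquad t(z)=T^{++}(z)+T^{--}(z),
\]
so that $t(z)\Psi=t(z)^*\Psi=\Psi$. Relations \eqref{eq:RTT} hold for $T$ as well. On $\ii\R$, the matrix $T(z)$ is a unitary times a scalar $1+o(1)$. By \eqref{eq:RTT} and the maximum principle,
\begin{equation}\label{eq:Tbound}
\|T^{\alpha\beta}(z)\|\le1+o(1)\qquad\text{uniformly on }\overline S.
\end{equation}
Define the symmetric function
\begin{equation}\label{eq:PmL}
P_{m,L}(y)=\langle T^{++}(y_1)\cdots T^{++}(y_m)\rangle=\langle T^{--}(y_1)\cdots T^{--}(y_m)\rangle.
\end{equation}
The operator $T^{++}(0)$ is the shift composed with a one-site projection. Hence $P_{m,L}(0)$ is the emptiness formation probability of the finite chain.

\subsection{An asymptotic relation for the monodromy matrix}

\begin{lemma}\label{lem:fusion}
In operator norm, uniformly in $z\in\ii\R$,
\[
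T^{\alpha\beta}(z)^*\,T^{\gamma\delta}(z)=\mathbf 1_{\beta=\delta}\,t(z)^*\,T^{\gamma\alpha}(z)+o(1),\qquad L\to\infty.
\]
\end{lemma}

\begin{proof}
Let $\mathsf L_j=\sR_{0j}(z+\eta)\sR_{0'j}(z)/(a(z)a(-z))$. The entries of $\mathsf L_L\cdots\mathsf L_1$ are
\[
O^{\alpha\beta\gamma\delta}(z)=\sT^{-\alpha,-\beta}(z+\eta)\,\sT^{\gamma\delta}(z)\big/(a(z)a(-z))^L.
\]
Put $g_\pm=e_\pm\otimes e_\pm$, $g_0=(e_+\otimes e_--e_-\otimes e_+)/\sqrt{2\Delta}$, and $s=\sqrt{2\Delta}\,[\eta]$. A direct computation shows that $\mathsf L_j$ preserves $\operatorname{span}(g_+,g_0,g_-)\otimes\mathbb C^2$. It acts there as $[z]/(a(z)a(-z))$ times the map
\begin{align*}
g_\pm\otimes e_\pm&\mapsto-a(z)\,g_\pm\otimes e_\pm,\\
g_\pm\otimes e_\mp&\mapsto[z+\eta]\,g_\pm\otimes e_\mp\mp s\,g_0\otimes e_\pm,\\
g_0\otimes e_\pm&\mapsto\pm s\,g_\pm\otimes e_\mp-[z]\,g_0\otimes e_\pm.
\end{align*}
On $\Re z=-\eta/2$ we have $-[z]=\overline{[z+\eta]}$ and $|[z]|^2+s^2=|a(z)|^2$. So on this line the restriction of $\mathsf L_j$ is unitary, if we declare $g_+,g_0,g_-$ orthonormal.

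Consequently, the operators
\begin{equation}\label{eq:small}
O^{\alpha\beta\gamma\delta}\ \ (\beta\ne\delta),\qquad O^{\alpha+\gamma+}-O^{\alpha-\gamma-}
\end{equation}
have norm at most $K$ on $\Re z=-\eta/2$. The same holds on $\Re z=\eta/2$, because $O^{\alpha\beta\gamma\delta}(z)^*=O^{\gamma\delta\alpha\beta}(-\bar z)$. Between the two lines the operators \eqref{eq:small} are holomorphic, periodic up to sign, and vanish to order $L$ on $\ii\pi\Z$. By the maximum principle their norms are at most $K|\beta_{\eta/2}(z)|^L$.

Thus on $\ii\R$ we have $(T^{\alpha\beta})^*T^{\gamma\delta}=\mathbf 1_{\beta=\delta}E^{\alpha\gamma}+o(1)$ for some operators $E^{\alpha\gamma}$. Summing $(T^{\beta\beta})^*T^{\gamma\alpha}$ over $\beta$ gives $t^*T^{\gamma\alpha}=E^{\alpha\gamma}+o(1)$.
\end{proof}

\section{Integral of the Izergin--Korepin determinant}\label{sec:integral}

\begin{proposition}\label{prop:integral}
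Locally uniformly for $|\Re y_j|<\delta$, the functions $P_{m,L}$ converge to a holomorphic function $P_m$. For $y_j$ distinct modulo $\ii\pi$,
\begin{equation}\label{eq:integral}
P_m(y)=\frac1{m!}\int
\frac{a(\mu-y)\,b(\mu-y)\det[\varphi(\mu_j-y_k)]_{j,k=1}^m}{a(\mu-\mu)\prod_{j\ne k}[y_j-y_k]}\,
\det[r(\lambda_j+\ii y_k)]_{j,k=1}^m\prod_{j=1}^m\frac{d\lambda_j}\pi .
\end{equation}
Here the integral is over $(\R/\pi\Z)^m$, $\mu_j=\frac\eta2+\ii\lambda_j$, and $a(\mu-\mu)=\prod_{j,k}a(\mu_j-\mu_k)$.
\end{proposition}

In particular, the limit $P(m)=P_m(0)$ exists, and $P_m$ is invariant under a common translation of the $y_j$.

\begin{proof}
We recall two formulas of the algebraic Bethe Ansatz. Let $\mathbb B(w)=\sT^{+-}(w)\,e_+^{\otimes L}$ for a set $w$, and let $D(w)=\prod_{j<k}[w_k-w_j]$. By Proposition \ref{prop:Bethe}, $\mathbb B(v)$ is a multiple of $\Psi$. The domain wall partition function with $n$ rows is \cite{Ize}
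\[
Z(\mu\mid y)=(-1)^{\binom n2}\,\frac{a(\mu-y)\,b(\mu-y)}{D(\mu)D(y)}\det[\varphi(\mu_j-y_k)]_{j,k=1}^n.
\]
The first formula is the multiple action formula \cite{KMSTc}:
\begin{equation}\label{eq:action}
\sT^{--}(y)\,\mathbb B(v)=\sum_{\substack{\mu\subset v,\ J\subset y\\|\mu|=|J|}}
\frac{Z(\mu\mid J)}{b(\mu-J)}\,b(\mu)^Lh(\mu-\mu^c)\;b(J^c)^Lh(J^c-w)\;\mathbb B(w),
\end{equation}
where $\mu^c=v\setminus\mu$, $J^c=y\setminus J$, and $w=\mu^c\cup J$. The second is Slavnov's formula \cite{Sla}: up to a nonzero factor independent of $w$,
\begin{equation}\label{eq:Slavnov}
\langle\Psi,\mathbb B(w)\rangle\ \propto\ \frac{a(w)^L\,a(v-w)}{D(w)}\,
\det\bigl[\varphi(v_j-w_k)-\fa(w_k)\varphi(w_k-v_j)\bigr]_{j,k=1}^{L/2}.
\end{equation}

At $w=v$ the matrix in \eqref{eq:Slavnov} becomes the Gaudin matrix
\[
\Gamma_{jk}=\mathbf 1_{j=k}(\log\fa)'(v_j)+2p_2(\lambda_j-\lambda_k).
\]
Since $p_2$ is a positive definite function, \eqref{eq:aprime} gives $\Gamma\ge cL$. In particular $\mathbb B(v)\ne0$.

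Let $\xi(z)$ solve $(\Gamma\xi)_j=\varphi(v_j-z)-\fa(z)\varphi(z-v_j)$. We claim that
\begin{equation}\label{eq:xi}
\xi_j(z)=\frac{r(\lambda_j+\ii z)}{L\,r(\lambda_j)}+o(L^{-1})
\end{equation}
uniformly in $j$ and $|\Re z|\le\delta$. Let $\epsilon$ be the difference between $\xi$ and the main term. From Proposition \ref{prop:Bethe}, Lemma \ref{lem:Lambda}, and $r+p_2*r=p_1$ we get $\|\Gamma\epsilon\|_\infty=o(1)$. Then $\|\epsilon\|_2=o(L^{-1/2})$, so $\|\epsilon\|_1=o(1)$. The part of $\Gamma\epsilon$ coming from $p_2$ is therefore $o(1)$, and the diagonal part gives $\|\epsilon\|_\infty=o(L^{-1})$.

Pair \eqref{eq:action} with $\Psi$ and divide by $\Lambda(y)\langle\Psi,\mathbb B(v)\rangle$. The Bethe equations give $b(\mu)^Lh(\mu-\mu^c)=a(\mu)^Lh(\mu^c-\mu)$. By \eqref{eq:Slavnov} and Cramer's rule, all products over $\mu^c$ cancel, and a term with $J=y$ equals
\[
\frac{Z(\mu\mid y)}{a(\mu-\mu)}\,\frac{D(\mu)}{D(y)}\,
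\frac{\det[\xi_j(y_k)]_{v_j\in\mu,\ 1\le k\le m}}{\prod_k(1+\fa(y_k))}.
\]
By \eqref{eq:xi}, the sum of these terms converges to \eqref{eq:integral}.

A term with $J\ne y$ is the same expression for the smaller set $J$, multiplied by $O(\fa(J^c))$. The sum of such terms is exponentially small. These estimates are uniform on compact sets where the $y_j$ are distinct. Cauchy's formula on a product of disjoint circles extends the convergence to coinciding $y_j$.
\end{proof}

\section{Decorated partition function}\label{sec:Z}

\subsection{Definition and symmetry}

In what follows, subscripts refer only to auxiliary spaces. Take rows $1,\ldots,l$ with parameters $w_i\in\overline S$, and rows $1',\ldots,k'$ with parameters $u_j\in\overline S$. Set
\begin{gather*}
\bT_w=T_1(w_1)\cdots T_l(w_l),\qquad \bT_u=T_{1'}(u_1)\cdots T_{k'}(u_k),\\
\bR_{iu}=\sR_{ik'}(w_i-u_k)\cdots\sR_{i1'}(w_i-u_1),\qquad \bR=\bR_{1u}\cdots\bR_{lu}.
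\end{gather*}
Thus $\bR$ is an $l\times k$ block of cross vertices. Dragging it through the chain gives
\[
\bY:=\bR\,\bT_w\bT_u=\bT_u\bT_w\,\bR.
\]

\begin{definition}\label{def:Z}
Let $\mathbf e$ be the auxiliary vector with spin $+$ in each $w$-row and spin $-$ in each $u$-row. The \emph{decorated partition function} is
\[
\cZ_L(u\mid w)=\langle\mathbf e\otimes\Psi,\ \bY\,(\mathbf e\otimes\Psi)\rangle.
\]
\end{definition}

The function $\cZ_L$ is symmetric in the $u_j$ and in the $w_i$ separately. Indeed, by \eqref{eq:YBE} and \eqref{eq:RTT}, a cross between two adjacent rows of the same family passes through $\bY$, and it acts on $\mathbf e$ by the same scalar at both ends. If one family is empty, $\cZ_L$ reduces to \eqref{eq:PmL}.

\subsection{Moving a row between the two families}

Let
\[
\rho(z)=\frac{[z]}{[z-\eta][z+\eta]}.
\]

\begin{lemma}\label{lem:glue}
For $z\in\ii\R$ and $u_j,w_i\in S$, as $L\to\infty$,
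\[
\prod_i\rho(w_i-z-\eta)\,\cZ_L(z+\eta,u\mid w)=\prod_j\rho(z-u_j)\,\cZ_L(u\mid z,w)+o(1).
\]
\end{lemma}

\begin{proof}
Label the extra row by $0$, put $z_i=w_i-z$, and let
\begin{gather*}
\bR_{0u}=\sR_{0k'}(z-u_k)\cdots\sR_{01'}(z-u_1),\qquad
\bR_{0w}=\sR_{0l}(-z_l)\cdots\sR_{01}(-z_1),\\
\bN=\sR_{01}(z_1-\eta)\cdots\sR_{0l}(z_l-\eta).
\end{gather*}
In this proof, brackets denote the expectation in $\mathbf e\otimes\Psi$, and $T=T_0(z)$. The two forms of $\bY$, together with \eqref{eq:RTT} and $t(z)\Psi=\Psi$, give
\begin{equation}\label{eq:two}
\cZ_L(u\mid z,w)=\bigl\langle(\bR_{0u}T)^{++}\bY\bigr\rangle,\qquad
\cZ_L(z+\eta,u\mid w)=\sum_\beta\bigl\langle(T^{+\beta})^*\,\bY\,t(z)\,\bN^{-\beta,-}\bigr\rangle.
\end{equation}
By the Yang--Baxter equation, $\bR_{0w}\bR_{0u}T\,\bY=\bY\,T\,\bR_{0u}\bR_{0w}$. Hence
\[
\bY\,t(z)=\tr_0\bigl(\bR_{0w}\bR_{0u}\,T\,\bY\,\bR_{0w}^{-1}\bR_{0u}^{-1}\bigr).
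\]
Insert this into \eqref{eq:two} and apply Lemma \ref{lem:fusion}. The factor $t(z)^*$ is absorbed by $\Psi$. Up to $o(1)$, we find that $\cZ_L(z+\eta,u\mid w)$ equals
\begin{equation}\label{eq:glue1}
\sum_{\alpha,\gamma}\Bigl\langle(\bR_{0w}\bR_{0u}T)^{\alpha+}\,\bY\,(\bR_{0u}^{-1})^{\gamma\alpha}
\sum_\beta(\bR_{0w}^{-1})^{\beta\gamma}\,\bN^{-\beta,-}\Bigr\rangle.
\end{equation}

By \eqref{eq:cross}, $(\bR_{0w}^{-1})^{\beta\gamma}$ is the $(-\gamma,-\beta)$ entry of $\sR_{0l}(\eta-z_l)\cdots\sR_{01}(\eta-z_1)$, divided by $\prod_ia(z_i)a(-z_i)$. So the sum over $\beta$ in \eqref{eq:glue1} is the scalar
\[
\mathbf 1_{\gamma=+}\prod_i\frac{[z_i][2\eta-z_i]}{a(z_i)\,a(-z_i)}.
\]
The remaining extra vertices are frozen. All $u$-spins in $\mathbf e$ are $-$, so
\[
(\bR_{0u}^{-1})^{+\alpha}\,\mathbf e=\mathbf 1_{\alpha=+}\prod_j\frac{b(u_j-z)}{a(u_j-z)\,a(z-u_j)}\;\mathbf e
=\mathbf 1_{\alpha=+}\prod_j\rho(z-u_j)\;\mathbf e.
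\]
Since $\alpha=+$ and all $w$-spins in $\mathbf e$ are $+$, the leftmost factor $\bR_{0w}$ acts as $\prod_ia(-z_i)$. What is left is the first expression in \eqref{eq:two}. Finally, $[z_i][2\eta-z_i]/a(z_i)=1/\rho(z_i-\eta)$.
\end{proof}

\subsection{Analytic continuation}

By \eqref{eq:Tbound} and Montel's theorem, we may fix a subsequence of $L$ along which all expectations of products of entries of $T$ converge locally uniformly in $S$. Their boundary values then converge weak-$*$ in $L^\infty$. Write $\cZ=\lim\cZ_L$. Since $P_m$ does not depend on the subsequence, this choice loses nothing.

Let $\mathbb A=\{|\Re y|<\eta\}/\ii\pi\Z$, which is an annulus. From \eqref{eq:f}, the function $f$ is even and holomorphic for $|\Re z|<2\eta$. Its only zeros there are simple zeros at $\pm\eta+\ii\pi\Z$, and
\begin{equation}\label{eq:ff}
f(z+\eta)f(z-\eta)=[z]\,\rho(z).
\end{equation}

\begin{proposition}\label{prop:cont}
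The function
\[
\cG_m(y)=\frac{P_m(y)}{f(0)^{m/2}\prod_{j<k}f(y_j-y_k)}
\]
extends to a bounded symmetric holomorphic function on $\mathbb A^m$. For $u_j,w_i\in S$ and $k+l=m$,
\begin{equation}\label{eq:cell}
P_m(u_1-\eta,\ldots,u_k-\eta,w_1,\ldots,w_l)=\prod_{i,j}\rho(w_i-u_j)\,\cZ(u\mid w).
\end{equation}
\end{proposition}

\begin{proof}
The hyperplanes $\Re y_j=0$ cut $\{|\Re y|<\eta\}^m$ into $2^m$ open cells. On each cell define a function by the right-hand side of \eqref{eq:cell}, with $\cZ_L$ in place of $\cZ$. Multiply it by $\prod_{j\ne k}[y_j-y_k][y_j-y_k-2\eta]$, which clears the denominators.

The result is bounded uniformly in $L$, holomorphic in each cell, and continuous on the closure of each cell. By symmetry and Lemma \ref{lem:glue}, its jumps across the faces tend to zero pointwise. Hence its limit satisfies the Cauchy--Riemann equations in the sense of distributions, and is holomorphic. So \eqref{eq:cell} is a meromorphic continuation of $P_m$. It inherits symmetry and periodicity.

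By \eqref{eq:ff}, in each cell
\begin{equation}\label{eq:Gcell}
\cG_m=f(0)^{-m/2}\,\frac{\prod_{i,j}f(w_i-u_j-\eta)}{\prod_{j<j'}f(u_j-u_{j'})\prod_{i<i'}f(w_i-w_{i'})}\cdot
\frac{\cZ(u\mid w)}{\prod_{i,j}[w_i-u_j]}.
\end{equation}
This is holomorphic in the cell, because $f(-\eta)=0$. Any polar hyperplane of $\cG_m$ would have the form $y_j-y_k\in\{0,\pm\eta\}+\ii\pi\Z$. Each such hyperplane meets an open cell, so there are no poles.

Finally, \eqref{eq:Gcell} is bounded on the sets where all $|\Re y_j|$ equal $s\eta$, uniformly in $\frac34\le s<1$. The maximum principle gives boundedness on $\mathbb A^m$.
\end{proof}

\section{Interpolation. Proof of Theorem \ref{thm:inhom} up to the amplitudes}\label{sec:interp}

The goal of this section is the following statement.

\begin{proposition}\label{prop:rigid}
There are numbers $A'_m$, depending only on the parity of $m$, such that $\cG_m(y)=A'_m+O(e^{-cm})$ uniformly in $y\in(\ii\R)^m$.
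\end{proposition}

The proof has three steps. We first write the boundary values of $\cZ_L$ as moments of a random function. Then we show that this function has an analytic limit. Last, we recover interior values from boundary values.

\subsection{Step 1. Recurrence and positivity on the boundary}

For real $x_1,\ldots,x_k$ and $x'_1,\ldots,x'_l$, let
\[
U_L(x\mid x')=\frac{\cZ_L(\ii x\mid\eta+\ii x')}{\prod_{i,j}[\eta+\ii x'_i-\ii x_j]}.
\]
This is the finite $L$ version of the last factor in \eqref{eq:Gcell}, evaluated on $(\partial\mathbb A)^m$.

\begin{lemma}\label{lem:loopL}
There are random variables $X_L(x)$ of modulus $1$, jointly measurable in $x\in[0,\pi)$, such that for all $k,l$, uniformly in $x,x'$,
\[
U_L(x\mid x')=(1+o(1))\,\E\prod_jX_L(x_j)\prod_i\overline{X_L(x_i')}.
\]
\end{lemma}

In particular, two variables drop out when $x_j=x_i'$. This is the analogue of Korepin's recurrence.

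\begin{proof}
Let $\widehat T(x)$ be the unitary matrix obtained from $T(\ii x)$ by multiplying by a positive scalar $1+o(1)$. Append to the chain $n$ sites with real parameters $s_1,\ldots,s_n$, not necessarily distinct. The transfer matrices of the extended chain,
\[
\tau(x)=\tr_0\bigl(R_{0n}(\ii x-\ii s_n)\cdots R_{01}(\ii x-\ii s_1)\,\widehat T_0(x)\bigr),
\]
commute with each other. Write $R_{ji}=R_{ji}(\ii s_j-\ii s_i)$ and $\widehat T_j=\widehat T_j(s_j)$. Since $R(0)$ is the transposition,
\[
\tau(s_j)=R_{j,j-1}\cdots R_{j1}\,\widehat T_j\,R_{jn}\cdots R_{j,j+1},
\]
and this operator is unitary. Induction on $k$, using $R_{jk}R_{kj}=1$, gives
\begin{equation}\label{eq:tauprod}
\tau(s_1)\cdots\tau(s_k)=\widehat T_1\cdots\widehat T_k\,(R_{1n}\cdots R_{1,k+1})\cdots(R_{kn}\cdots R_{k,k+1}).
\end{equation}

Let $\Omega=e_-^{\otimes n}\otimes\Psi$. It is fixed by every $R_{ji}$. Suppose that the list $s$ contains $x_1,\ldots,x_k,x_1',\ldots,x_l'$, counted with multiplicity. Consider
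\begin{equation}\label{eq:gram}
\bigl\langle\tau(x_1')\cdots\tau(x_l')\,\Omega,\ \tau(x_1)\cdots\tau(x_k)\,\Omega\bigr\rangle.
\end{equation}
By \eqref{eq:YBE}, permuting the $s_j$ conjugates $\tau$ by a unitary that fixes $\Omega$. So we may assume that $s$ starts with $x$ and continues with $x'$.

By \eqref{eq:tauprod}, the second vector in \eqref{eq:gram} is $\widehat T_1\cdots\widehat T_k\,\Omega$. Apply \eqref{eq:tauprod} again, now regarding the first $k$ new sites as part of the chain. It shows that the first vector is $\widetilde T_{k+1}\cdots\widetilde T_{k+l}\,\Omega$, where $\widetilde T_i=R_{ik}\cdots R_{i1}\widehat T_i$. Only the entries $\widetilde T_i^{--}$ contribute to \eqref{eq:gram}.

By \eqref{eq:cross} and \eqref{eq:RTT}, with $u=\ii x$ and $w=\eta+\ii x'$,
\[
\bigl(\widetilde T_{k+i}^{--}\bigr)^*=(1+o(1))\,\frac{(\bR_{iu}T_i(w_i))^{++}}{\prod_j[w_i-u_j]},
\]
where $1+o(1)$ is a scalar. Also $\bY=(\bR_{1u}T_1)\cdots(\bR_{lu}T_l)\,\bT_u$, and $\cZ_L$ is symmetric in $w$. It follows that \eqref{eq:gram} equals $(1+o(1))\,U_L(x\mid x')$ and does not depend on the remaining $s_j$.

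Thus \eqref{eq:gram} defines a function of the element $\sum_j\delta_{x_j}-\sum_i\delta_{x_i'}$ of the free abelian group generated by $[0,\pi)$. Any finite collection of its values can be computed in a single extended chain with enough copies of each parameter. Since the $\tau(s_j)$ are commuting unitaries, the function is positive definite. By Bochner's theorem it is the expectation of a random character $X_L$. The covariance of $X_L$ is continuous, so $X_L$ has a jointly measurable version.
\end{proof}

\subsection{Step 2. A random analytic loop}

Put $V(x)=-\log f(\ii x)$. It is real and $\pi$-periodic, and it is holomorphic for $|\operatorname{Im}x|<\eta$.

\begin{lemma}\label{lem:loop}
There is a random real analytic map $X\colon\R/\pi\Z\to\{|z|=1\}$ with the following properties.
\begin{enumerate}
\item The $n$-th Fourier coefficient of $X'/X$ is bounded by $Me^{-\eta|n|/8}$, where $M$ is random and $\E M<\infty$.
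\item For every $m$, the function $\cG_m$ extends continuously to $\overline{\mathbb A}{}^{\,m}$. At $y_j=\ii x_j-\varepsilon_j\eta$, with $x_j$ real and $\varepsilon_j=\pm1$,
\begin{equation}\label{eq:boundary}
\cG_m(y)=\exp\Bigl(\frac12\sum_{j,k=1}^m\varepsilon_j\varepsilon_kV(x_j-x_k)\Bigr)\;\E\prod_{j=1}^mX(x_j)^{\varepsilon_j}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We first find the limit of the covariance of $X_L$. Write $P_2(y_1,y_2)=\mathsf p(y_1-y_2)$. By Proposition \ref{prop:cont}, $\mathsf p$ is holomorphic for $|\Re z|<2\eta$, and $\mathsf p(\eta)=0$. For $k=l=1$ and $z=w-u$, the two forms of $\bY$ give
\begin{align*}
\cZ_L(u\mid w)&=[z]\,\langle T^{++}(w)T^{--}(u)\rangle+[\eta]\,\langle T^{-+}(w)T^{+-}(u)\rangle,\\
\cZ_L(w\mid u)&=-[z]\,\langle T^{--}(w)T^{++}(u)\rangle+[\eta]\,\langle T^{-+}(w)T^{+-}(u)\rangle.
\end{align*}
The first expectation in each line equals $\frac12-P_{2,L}(u,w)$. Subtract the two lines, pass to the limit, and use \eqref{eq:cell} for $\cZ(w\mid u)$:
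\[
\frac{\cZ(u\mid w)}{[z]}=1-2\,\mathsf p(z)-\mathsf p(\eta-z)\,\frac{[z-\eta][z+\eta]}{[z]^2}.
\]
The right-hand side is periodic and holomorphic for $0<\Re z<2\eta$, and equals $1$ at $z=\eta$. Its restriction to $\Re z=\eta$ is the weak-$*$ limit of the covariance of $X_L$. Therefore the Fourier coefficients of $X_L$ satisfy
\[
\E|\widehat X_L(n)|^2\to\kappa_n,\qquad \kappa_n\le Ke^{-\eta|n|},\qquad\sum_n\kappa_n=1.
\]

Since also $\sum_n|\widehat X_L(n)|^2=1$, the laws of the $X_L$ are tight in $L^2(\R/\pi\Z)$. Let $X$ be a subsequential limit in law. Then $|X|=1$ almost everywhere and $\E|\widehat X(n)|^2=\kappa_n$. The random variable $M_0=\sum_n|\widehat X(n)|e^{\eta|n|/4}$ has a finite second moment. So $X$ is analytic. As $X'/X=\overline XX'$, property (1) holds with $M=KM_0^2$.

By Lemma \ref{lem:loopL}, the weak-$*$ limit of $U_L$ is $\E\prod X(x_j)\prod\overline{X(x'_i)}$. Then \eqref{eq:Gcell} shows that the boundary values of $\cG_m$ on $(\partial\mathbb A)^m$ agree with \eqref{eq:boundary} almost everywhere. A bounded holomorphic function is the Poisson integral of these boundary values. The right-hand side of \eqref{eq:boundary} is continuous, so (2) follows.
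\end{proof}

\subsection{Step 3. From the boundary to the interior}

Fix $y_1,\ldots,y_{2n}\in\ii\R$, and let
\[
B(z)=\prod_{j=1}^{2n}\beta_\eta(z-y_j).
\]
This is a proper holomorphic map of degree $2n$ from $\mathbb A$ to the unit disc. Let $y(W)$ be the multiset of solutions of $B(z)=W$, so that $y(0)=y$.

Since $B(-\bar z)=\overline{B(z)}$, we can write $B(\pm\eta+\ii x)=e^{\pm\ii\Phi(x)}$. By the Hopf lemma and the argument principle, $\Phi'>0$ and $\Phi(x+\pi)=\Phi(x)+2\pi n$. For $W=e^{\ii\alpha}$ with $|\alpha|\le\pi$, the multiset $y(W)$ consists of the points $\ii x_j-\eta$ and $\ii x_j'+\eta$, $1\le j\le n$, where
\[
\Phi(x_j)=2\pi j-\alpha,\qquad\Phi(x_j')=2\pi j+\alpha.
\]
The two sets of points nearly cancel against analytic test functions.

\begin{lemma}\label{lem:equi}
Let $g$ be a function on $\R$ such that $g'$ is $\pi$-periodic, with $k$-th Fourier coefficient bounded by $Me^{-\eta|k|/8}$. Then, uniformly in $y$ and $\alpha$,
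\[
\sum_{j=1}^n\bigl(g(x_j')-g(x_j)\bigr)=\frac\alpha\pi\int_0^\pi g'(x)\,dx+O(Me^{-cn}).
\]
\end{lemma}

\begin{proof}
Expand the $2\pi$-periodic indicator of $[-|\alpha|,|\alpha|]$ in its Fourier series, which converges boundedly. The left-hand side becomes
\[
\int_0^\pi g'(x)\Bigl(\frac\alpha\pi+\sum_{k\ne0}\frac{\sin k\alpha}{\pi k}\,e^{\ii k\Phi(x)}\Bigr)dx.
\]
For $k>0$ we have $e^{\ii k\Phi(x)}=B(\eta+\ii x)^k$. Shift the contour to $\operatorname{Im}x=\eta/20$. There $|g'|\le KM$. Also $|B(\eta+\ii x)|\le e^{-cn}$ there, because $|\beta_\eta|$ is bounded away from $1$ on $\Re z=19\eta/20$. For $k<0$ shift the contour in the opposite direction. Summing over $k$ gives the claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid}]
Let $\mathsf w$ be the winding number of $X$. Apply Lemma \ref{lem:equi} to a continuous branch of $\arg X$, and to the translates of $V$. For $|W|=1$ we obtain
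\begin{equation}\label{eq:approx}
\prod_{j=1}^n\frac{X(x_j)}{X(x_j')}=W^{-2\mathsf w}+O(Me^{-cn}),\qquad
\sup_{x\in\R}\Bigl|\sum_{j=1}^n\bigl(V(x-x_j)-V(x-x_j')\bigr)\Bigr|=O(e^{-cn}).
\end{equation}

Let $m=2n$. Since $\cG_m$ is symmetric, $\cG_m(y(W))$ is holomorphic in the unit disc and continuous on its closure. By \eqref{eq:boundary} and \eqref{eq:approx}, on the unit circle it equals $\E W^{-2\mathsf w}+O(e^{-cm})$. Averaging over the circle gives
\[
\cG_m(y)=\operatorname{Prob}(\mathsf w=0)+O(e^{-cm}).
\]

Let $m=2n+1$. By translation invariance we may assume that one variable is $0$, and we build $B$ from the other $2n$. First put the remaining variable at a boundary point $y_0=\ii x_0-\varepsilon_0\eta$. The same averaging gives
\[
\cG_m(y_0,y_1,\ldots,y_{2n})=e^{V(0)/2}\,\E\bigl[X(x_0)^{\varepsilon_0}\mathbf 1_{\mathsf w=0}\bigr]+O(e^{-cm}),
\]
uniformly in $y_0$. Now integrate over $y_0\in\partial\mathbb A$ against the harmonic measure seen from $0$. The main term becomes a number independent of $n$ and of $y_1,\ldots,y_{2n}$.
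\end{proof}

\section{Evaluation at roots of unity. Proof of Theorems \ref{thm:main} and \ref{thm:inhom}}\label{sec:roots}

By Proposition \ref{prop:rigid}, it remains to find the limits of $\cG_m$ along one convenient sequence of points. Take $y_k=\ii x_k$ with $x_k=\pi k/m$. The function $V$ is analytic with mean $\eta$, so
\[
\prod_{j,k=1}^mf(y_j-y_k)^{1/2}=q^{m^2/2}(1+o(1)).
\]
Hence the equality $A_m'=A_m$, and with it both theorems, follows from the next statement.

\begin{proposition}\label{prop:roots}
For $y_k=\ii\pi k/m$ we have $q^{-m^2/2}P_m(y)=A_m+o(1)$ as $m\to\infty$.
\end{proposition}

Set
\[
Q=q^2,\qquad z_j=e^{2\ii\lambda_j},\qquad\omega_k=e^{2\ii x_k},\qquad t_n=\sum_jz_j^n.
\]
We work in $L^2\bigl((\R/\pi\Z)^m\bigr)$ with the measure $\frac1{m!}\prod_jd\lambda_j/\pi$. The elementary factors in \eqref{eq:integral} are
\begin{gather*}
a(\mu-y)\,b(\mu-y)=(4q)^{-m^2}\prod_j|1-q^mz_j^m|^2,\qquad
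a(\mu-\mu)=(2q)^{-m^2}\prod_{j,k}(1-Qz_j/z_k),\\
\prod_{j\ne k}[y_j-y_k]=2^{-m(m-1)}m^m.
\end{gather*}
Therefore
\begin{equation}\label{eq:pairing}
q^{-m^2/2}P_m(y)=\langle\mathcal I,\ \mathcal W\,\mathcal F\rangle,
\end{equation}
where the three real functions on the right are
\begin{gather*}
\mathcal I=\frac{\det[p_1(\lambda_j-x_k)]}{m^{m/2}q^{m^2/4}},\qquad
\mathcal F=\frac{\det[r(\lambda_j-x_k)]}{m^{m/2}q^{m^2/4}},\\
\mathcal W=\prod_j|1-q^mz_j^m|^2\,\exp\Bigl(\sum_{n\ge1}\frac{Q^n}n|t_n|^2\Bigr).
\end{gather*}

At this special point the Izergin--Korepin determinant $\mathcal I$ is almost proportional to $\mathcal F$.

\begin{lemma}\label{lem:IK}
There are numbers $I_m\to2(-Q;Q)_\infty^2$ such that $\|\mathcal I-I_m\mathcal F\|\to0$.
\end{lemma}

\begin{proof}
For $g=\sum_l\widehat g(l)z^l$ and $-m/2<n\le m/2$, put $g^{(n)}=q^{-|n|}\sum_{l\equiv n\,(m)}\widehat g(l)z^l$. The sum of $|n|$ over this range is $\lfloor m^2/4\rfloor$, so
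\[
\det[g(\lambda_j-x_k)]=q^{\lfloor m^2/4\rfloor}\det[\omega_k^{-n}]\,\det[g^{(n)}(\lambda_j)],
\qquad\bigl|\det[\omega_k^{-n}]\bigr|=m^{m/2}.
\]

The coefficient of $z^l$ in $p_1^{(n)}-(1+Q^{|n|})\,r^{(n)}$ vanishes for $l=n$. For other $l\equiv n$ it is at most $q^{|l|+|n|}\le q^{|l-n|}$ in absolute value. So this difference has norm $O(q^m)$.

Each of the two functions has norm at most $1+Kq^{m-2|n|}$, and the product of these bounds over $n$ stays bounded. The norm of a determinant $\det[g_n(\lambda_j)]$ is at most $\prod_n\|g_n\|$. Replacing one column at a time, we get $\|\mathcal I-I_m\mathcal F\|=O(mq^m)$ with $I_m=\prod_{-m/2<n\le m/2}(1+Q^{|n|})$.
\end{proof}

The determinant $\mathcal F$ factorizes.

\begin{lemma}\label{lem:Frob}
Let $\vartheta(\zeta)=\sum_{n\in\Z}q^{(n+(m-1)/2)^2}\zeta^n$ and $\zeta=\prod_jz_j/\omega_j$. Uniformly in $\lambda$,
\[
\mathcal F^2=(1+o(1))\,\frac{q^{-1/2}\,|\vartheta(\zeta)|^2}{4\,(Q;Q)_\infty^2(-Q;Q)_\infty^4}\,
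\prod_{j<k}|z_j-z_k|^2\,\exp\Bigl(-\sum_{n\ge1}\frac{2Q^n}{1-Q^n}\frac{|t_n|^2}n\Bigr).
\]
\end{lemma}

\begin{proof}
Write $\theta(x)=\theta(x;Q)$. Kronecker's identity gives
\[
r(\lambda)=(Q;Q)_\infty^2\,\frac{\theta(-qz)}{\theta(-1)\,\theta(qz)},\qquad z=e^{2\ii\lambda}.
\]
Frobenius's determinant \cite{Fro} reads
\[
\det\Bigl[\frac{\theta(-\xi_j\xi_k')}{\theta(-1)\theta(\xi_j\xi_k')}\Bigr]_{j,k=1}^m
=\frac{\theta(-\prod_j\xi_j\xi_j')}{\theta(-1)}\,
\frac{\prod_{j<k}\xi_k\xi_k'\,\theta(\xi_j/\xi_k)\,\theta(\xi_j'/\xi_k')}{\prod_{j,k}\theta(\xi_j\xi_k')}.
\]
Take $\xi_j=qz_j$ and $\xi'_k=\omega_k^{-1}$, and square the modulus. The monomials contribute $q^{m(m-1)}$. Next,
\[
\prod_{j<k}|\theta(z_j/z_k)|^2=(Q;Q)_\infty^{-2m}\prod_{j<k}|z_j-z_k|^2\,
\exp\Bigl(-\sum_{n\ge1}\frac{2Q^n}{1-Q^n}\frac{|t_n|^2}n\Bigr).
\]
At $z=\omega$ this equals $(Q;Q)_\infty^{-2m}m^m(1+o(1))$. The denominator is
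\[
\prod_{j,k}\theta(qz_j/\omega_k)=\prod_j\theta(q^mz_j^m;Q^m)=1+O(mq^m).
\]
Finally, $\theta(-1)=2(-Q;Q)^2_\infty$, and the Jacobi triple product identity gives $\theta(-q^m\zeta)=q^{-(m-1)^2/4}\vartheta(\zeta)/(Q;Q)_\infty$. Collecting the factors proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:roots}]
With respect to our measure, $\prod_{j<k}|z_j-z_k|^2$ is the eigenvalue density of a Haar unitary matrix. The function $\vartheta$ is bounded uniformly in $m$. In $\mathcal W^2\mathcal F^2$, the coefficient of $|t_n|^2/n$ in the exponent is $2Q^n-2Q^n/(1-Q^n)<0$. Hence $\|\mathcal W\mathcal F\|$ is bounded. By \eqref{eq:pairing} and Lemma \ref{lem:IK},
\[
q^{-m^2/2}P_m(y)=I_m\,\langle\mathcal F,\mathcal W\mathcal F\rangle+o(1).
\]

The last integrand is nonnegative, so we may drop uniform factors $1+o(1)$ from it. A common rotation of the $z_j$ preserves each $|t_n|$. Averaging over such rotations replaces $|\vartheta(\zeta)|^2$ by
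\[
\Theta_m=\sum_{n\in\Z+\frac{m-1}2}Q^{n^2}.
\]
What remains is the Haar expectation of $\exp(-\sum_nc_n|t_n|^2/n)$, where
\[
c_n=\frac{2Q^n}{1-Q^n}-Q^n>0,\qquad 1+c_n=\frac{1+Q^{2n}}{1-Q^n}.
\]

For Haar unitary matrices, $\E|t_n|^2\le n$, and any finite number of the variables $|t_n|^2/n$ converge jointly to independent standard exponentials \cite{DS}. The $c_n$ are summable and the integrand is at most $1$. So the expectation tends to $\prod_n(1+c_n)^{-1}=(Q;Q)_\infty/(-Q^2;Q^2)_\infty$. Altogether,
\[
q^{-m^2/2}P_m(y)=\frac{q^{-1/2}\,\Theta_m}{2\,(Q;Q)_\infty\,(-Q;Q)_\infty^2\,(-Q^2;Q^2)_\infty}+o(1).
\]

By the triple product identity,
\[
\Theta_m=\begin{cases}
2q^{1/2}\,(Q^2;Q^2)_\infty(-Q^2;Q^2)_\infty^2,&m\text{ even};\\[2pt]
(Q^2;Q^2)_\infty(-Q;Q^2)_\infty^2,&m\text{ odd}.
\end{cases}
\]
Using $(Q,-Q;Q)_\infty=(Q^2;Q^2)_\infty$ and $(-Q;Q)_\infty=(-Q,-Q^2;Q^2)_\infty$, we arrive at \eqref{eq:A}.
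\end{proof}

Propositions \ref{prop:rigid} and \ref{prop:roots} prove Theorem \ref{thm:inhom}. Setting $y=0$ gives Theorem \ref{thm:main}.

\end{document}
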